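\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\SS}{\mathcal{S}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\e}{\varepsilon}

\title{Clique decompositions of dense graphs of every order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that there is an absolute constant $C$ such that, for each $r\ge 3$, every $K_r$-divisible graph $G$ with minimum degree at least $(1-r^{-C})|G|$ has a $K_r$-decomposition. No assumption is made on the order of $G$, so the cliques may be polynomially large. In particular, any sparse enough partial Steiner system with polynomially large blocks can be completed.

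Montgomery showed that minimum degree $(1-1/(100r))|G|$ gives a fractional $K_r$-decomposition, whatever the order of $G$. We show that this has no exact analogue. The same degree condition does not force an exact decomposition unless $|G|\ge\exp(r^{1/2-o(1)})$, and when $|G|$ is polynomial in $r$ minimum degree at least $(1-r^{-2+o(1)})|G|$ is needed.
\end{abstract}

\section{Introduction}
A $K_r$-decomposition of a graph $G$ is a partition of its edges into copies of the $r$-vertex clique $K_r$. For one to exist, $G$ must be \emph{$K_r$-divisible}: $r-1$ must divide every degree, and $\binom r2$ must divide $e(G)$. A $K_r$-decomposition of $K_n$ is a Steiner system $S(2,r,n)$. Kirkman~\cite{Kirkman} proved in 1847 that divisibility is sufficient for these systems to exist when $r=3$. Wilson~\cite{Wilson} proved the same for each $r$ once $n$ is large, and Keevash~\cite{K14} extended this to hypergraphs.

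Much subsequent work, beginning with Gustavsson~\cite{Gus}, has replaced $K_n$ by a graph with high minimum degree. Barber, K\"uhn, Lo and Osthus~\cite{BKLO}, and then Glock, K\"uhn, Lo, Montgomery and Osthus~\cite{GKLMO}, reduced this problem for large graphs to its fractional relaxation. A \emph{fractional $K_r$-decomposition} is a non-negative weighting of the $r$-cliques in which the cliques through each edge have total weight~$1$. Delcourt and Postle~\cite{DP} recently solved the problem for triangles, proving a conjecture of Nash-Williams. For larger cliques, the correct dependence on $r$ was found by Montgomery.

\begin{theorem}[Montgomery~\cite{M}]\label{frac}
For each $r\ge4$, every graph $G$ with $\delta(G)\ge(1-1/(100r))|G|$ has a fractional $K_r$-decomposition.
\end{theorem}

By a construction of Delcourt, Henderson, Lesgourgues and Postle~\cite{DHLP}, the factor $1/100$ cannot be raised beyond $2\sqrt2-2+o(1)$.

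Theorem~\ref{frac} holds for graphs of every order, whereas its consequences for exact decompositions need $|G|$ to be enormous compared with $r$. Even for complete graphs, the explicit bounds in the literature are more than exponential in $r$ (see Chang~\cite{Chang}). The best of which we are aware is $n\ge\exp(O(r^7\log r))$, due to Keevash~\cite{K24}. There is a reason for this. A random graph on $n$ vertices with density $1/2$ has no clique on $3\log_2 n$ vertices, so for larger $r$ one cannot expect to cover most of the edges by removing cliques at random.

In this paper, we prove a minimum degree theorem for exact decompositions which, like Theorem~\ref{frac}, holds for all graphs.

\begin{theorem}\label{main}
There is an absolute constant $C$ such that the following holds for each $r\ge3$. Every $K_r$-divisible graph $G$ with $\delta(G)\ge(1-r^{-C})|G|$ has a $K_r$-decomposition.
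\end{theorem}

The degree condition implies that $|G|\ge r^C$, and nothing more is required of $|G|$. This has the following consequences for designs. Recall that a $2$-$(n,r,\lambda)$ design is a $K_r$-decomposition of the multigraph $\lambda K_n$, with repeated cliques allowed.

\begin{corollary}\label{designs}
Let $r\ge3$, and let $C$ be as in Theorem~\ref{main}.
\begin{itemize}
\item[(i)] If $K_n$ is $K_r$-divisible, then any set of edge-disjoint $r$-cliques in $K_n$ in which each vertex appears fewer than $n/r^{C+1}$ times, and $n\ge r^{C+1}$, extends to an $S(2,r,n)$.
\item[(ii)] If $n\ge r^{C+8}$, $(r-1)\mid\lambda(n-1)$ and $r(r-1)\mid\lambda n(n-1)$, then there is a $2$-$(n,r,\lambda)$ design.
\end{itemize}
\end{corollary}

It is natural to ask whether the degree condition in Theorem~\ref{main} can be relaxed to that in Theorem~\ref{frac}, at least when $|G|$ exceeds a large power of $r$. Our second result shows that it cannot.

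\begin{theorem}\label{lower}
There is an absolute constant $C'$ such that the following holds. Let $r\ge3$ and $n\ge r^4$ be such that $K_n$ is $K_r$-divisible and
\[
\e:=\frac{C'(\log n)^2\log r}{r^2}\le\frac18 .
\]
Then there is a $K_r$-divisible graph $G$ with $n$ vertices and $\delta(G)\ge(1-\e)n$ which has no $K_r$-decomposition.
\end{theorem}

For some absolute $c>0$ and all such $n\le\exp(c\sqrt{r/\log r})$, we have $\e\le1/(100r)$. Thus, these graphs have fractional decompositions but no exact ones. For cliques of polynomial size, Theorems~\ref{main} and~\ref{lower} show that the proportion of non-neighbours that can be tolerated is between $r^{-C}$ and $r^{-2+o(1)}$, while in the fractional problem it has order $1/r$.

We do not determine the correct exponent here, nor the best constant in Theorem~\ref{frac}. Our proof of Theorem~\ref{main} shows that, for some absolute $c>0$, it is enough that $|G|\ge r^{708}/c$ and $\delta(G)\ge(1-cr^{-34})|G|$. We have made no effort to optimise these exponents.

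Several of our tools are adapted from earlier work. Algebraic templates which can be locally switched to include a given clique were introduced by Keevash~\cite{K14}, and exchanges between two decompositions of a small complete partite graph are used in~\cite{K24}. Our absorbers are a partite version of the transformers in~\cite{BKLO}. The integer relations among cliques in Section~\ref{calc} go back to Graver and Jurkat~\cite{GJ} and Wilson~\cite{W73}, and we use them to make corrections inside larger cliques, as in~\cite{M}. Theorem~\ref{lower} uses a random exposure order, as in the entropy bound of Linial and Luria~\cite{LL}. The main new ingredient is a switch of polynomial size that inserts an almost arbitrary clique into a template (Lemma~\ref{insert}). It allows the template to cover nearly the whole graph, so that no random removal of cliques is needed.

After our notation, we sketch the proof in Section~\ref{sketch}. In Section~\ref{partite} we decompose partite graphs, and in Section~\ref{tidy} we prove the lemmas that reduce the general problem to this case. We prove Theorem~\ref{main} and Corollary~\ref{designs} in Section~\ref{finish}, and Theorem~\ref{lower} in Section~\ref{none}. One linear algebraic calculation is deferred to Section~\ref{calc}.

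\subsection{Notation}
Once $r$ is fixed, \emph{divisible}, \emph{decomposition} and \emph{decomposable} refer to $K_r$. An integer weighting of edges is divisible if its weighted degrees are multiples of $r-1$ and its total weight is a multiple of $\binom r2$. Each vertex counts as one of its own non-neighbours, and $d(v,U)$ is the number of neighbours of $v$ in $U$. An $r$-partite graph is \emph{balanced} if each vertex has the same number of neighbours in each of the other $r-1$ classes.

For a graph $\Gamma$ on $[m]$ and disjoint sets $V_1,\dots,V_m$ of size $N$, the blow-up $\Gamma(N)$ consists of all edges between $V_i$ and $V_j$ with $ij\in E(\Gamma)$. Constants implicit in $O(\cdot)$ are absolute, and $\log$ is the natural logarithm.

\section{Proof sketch}\label{sketch}
Theorem~\ref{main} rests on the following partite version of it.

\begin{lemma}\label{partitelemma}
There is an absolute constant $0<c_0<1$ such that the following holds. Let $r\ge3$, let $q$ be a prime with $r\le q\le2r$, let $\theta_0=c_0r^{-32}$, and let $N\ge\theta_0^{-2}$ be a power of $q$. Let $G$ be a balanced $r$-partite graph with classes of size $N$, in which each vertex has at most $\theta_0N$ non-neighbours in each other class. Then $G$ has a $K_r$-decomposition.
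\end{lemma}

\subsection{Decomposing partite graphs}
The complete $r$-partite graph with classes of size $N$ has a standard linear decomposition, which we call the \emph{template}. Most template cliques lie in $G$, and they cover all of $G$ except for a sparse balanced graph $L$. We find a sparse graph $A$ such that both $A$ and $A\cup L$ are decomposable. It then suffices to alter the template, away from $L$, so that it contains the cliques in a decomposition of $A$.

A clique which differs from a template clique in $k$ vertices can be inserted by changing at most $q^{2k}$ template cliques. Used directly with $k=r$, this has exponential cost. However, a line meets a parabola at most twice. This will let us obtain the clique we want by one exchange from $q^2$ cliques, each of which has $k\le2$.

\subsection{Reducing to partite graphs}
Given a general graph $G$, we split it into $m$ classes whose size is a power of $q$, where $m$ is polynomial in $r$. We take an almost complete decomposable graph $\Gamma$ on $[m]$, and remove cliques from $G$ to cover all the edges outside $\Gamma(N)$. We then remove further cliques so that the graph between each adjacent pair of classes is regular, always with the same degree. To decide how many cliques of each type to remove, we apply Theorem~\ref{frac} to $\Gamma$. Finally, each clique in the decomposition of $\Gamma$ gives a graph to which Lemma~\ref{partitelemma} applies.

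\section{Switching cliques into a template}\label{partite}
In this section we prove Lemma~\ref{partitelemma}. Let $r,q,\theta_0,N$ be as in that lemma, with $c_0$ sufficiently small.

\subsection{The template}
Let $W$ be a vector space over $\F_q$ with $|W|=N$, and view $1,\dots,r$ as distinct elements of $\F_q$. Let $K$ be the complete $r$-partite graph whose classes $W_1,\dots,W_r$ are copies of $W$. We call the elements $x=(x_1,x_2)$ of $W^2$ \emph{points}. Let $f_i(x)=x_1+ix_2$, and let $T_x$ be the clique whose vertex in $W_i$ is $f_i(x)$, for each $i\in[r]$.

If $i\ne j$, then $(f_i,f_j)$ is a bijection from $W^2$ to $W^2$. Hence, each edge $e$ of $K$ is in exactly one clique $T_x$, and we write $\tau(e)=x$. For a subgraph $J$ of $K$, let $\tau(J)=\{\tau(e):e\in E(J)\}$. For $X\subseteq W^2$, let $T[X]=\bigcup_{x\in X}T_x$.

A \emph{line} is a set $\{x:\alpha x_1+\beta x_2=w\}$ with $(\alpha,\beta)\in\F_q^2\setminus\{0\}$ and $w\in W$. The lines fall into $q+1$ parallel classes, each partitioning $W^2$ into $N$ sets of size $N$. Non-parallel lines meet in exactly one point. We identify the vertex $v\in W_i$ with the line $\{x:f_i(x)=v\}$, so that $\tau(uv)$ is the intersection of $u$ and $v$. A set of points is \emph{$\Delta$-bounded} if it has at most $\Delta$ points on each line. Such a set has size at most $\Delta N$.

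We will twice use a process of the following kind. At each step a random experiment, which may depend on earlier outcomes, produces a list of at most $M$ points. Each point in the list is uniformly distributed either on $W^2$, or on a line determined before the experiment, called its \emph{anchor}. Some outcomes are designated \emph{good}, and in a good outcome the points in the list are distinct.

\begin{lemma}\label{select}
Let $M,\Delta\ge1$ with $120qM^2\Delta\le N$, and let $X\subseteq W^2$ be $\Delta$-bounded. Suppose that, as long as the outcomes are good, each step has a good outcome with probability at least $1/2$, at most $\Delta N$ points are produced in total, and each line is the anchor of at most $\Delta$ of them. Then there is a sequence of good outcomes in which the points produced are distinct, lie outside $X$, and form with $X$ a $30qM\Delta$-bounded set.
\end{lemma}
\begin{proof}
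Let $X'$ consist of $X$ and the points produced so far, so that $|X'|\le2\Delta N$. Call a line \emph{heavy} if it contains at least $16(q+1)M\Delta$ points of $X'$. Each point is on $q+1$ lines, so at most $N/(8M)$ lines are heavy. At each step we choose a good outcome in which no new point is in $X'$, or on a heavy line other than its anchor. Under this rule, each line always has at most
\[
16(q+1)M\Delta+M+\Delta\le30qM\Delta
\]
points of $X'$.

Each point in the next list therefore lies in $X'$ with probability at most $30qM\Delta/N\le1/(4M)$. It lies on any given line other than its anchor with probability at most $1/N$. Thus, the rule is broken with probability at most $1/2+1/4+1/8<1$, and a suitable outcome exists.
\end{proof}

\subsection{Inserting one clique}
Call a clique $z=(z_1,\dots,z_r)$ of $K$ \emph{generic} if $\sum_i\alpha_iz_i\ne0$ in $W$ whenever $\alpha\in\F_q^r\setminus\{0\}$ has at most four non-zero entries and $\sum_i\alpha_i=0$.

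\begin{lemma}\label{insert}
Let $z$ be a generic $r$-clique of $K$. Then there is a random list of at most $q^6$ points, each uniformly distributed on $W^2$ or on a fixed line meeting $\tau(z)$, such that the following holds with probability at least $1/2$. The points are distinct, and together with $\tau(z)$ they form a set $P$ such that $T[P]$ has a decomposition containing $z$.
\end{lemma}
\begin{proof}
Choose $a=(a_1,a_2)\in W^2$ and $u\in W$ uniformly and independently. For each $i\in[r]$, define $g_i:\F_q\to W_i$ by $g_i(i^2)=z_i$ and $g_i(t)=f_i(a)+tu$ for $t\ne i^2$. For each $\gamma\in\F_q^2$, consider the cliques
\[
Q_\gamma=\big(g_i(\gamma_1+i\gamma_2)\big)_{i\in[r]}\quad\text{and}\quad
Q'_\gamma=\big(g_i(\gamma_1+i\gamma_2+i^2)\big)_{i\in[r]}.
\]
Between $W_i$ and $W_j$, each of these two families uses the edge $g_i(s)g_j(t)$ once for each $(s,t)\in\F_q^2$. The families thus cover the same multiset of edges. Note that $Q'_0=z$.

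Let $x^\gamma=a+(\gamma_1u,\gamma_2u)$ and $I_\gamma=\{i\in[r]:\gamma_1+i\gamma_2=i^2\}$. Then $|I_\gamma|\le2$, and each pair in $[r]$ is equal to $I_\gamma$ for exactly one $\gamma$. Let $w_i=z_i-f_i(a)-i^2u$, so that
\begin{equation}\label{wi}
w_i=z_i-f_i(x^\gamma)\quad\text{for each }i\in I_\gamma.
\end{equation}
Hence, $Q_\gamma$ is obtained from $T_{x^\gamma}$ by adding $w_i$ to its vertex in $W_i$, for each $i\in I_\gamma$.

Let $U_\gamma$ be the span of $\{w_i:i\in I_\gamma\}$, and let $P_\gamma=x^\gamma+U_\gamma^2$. Then $T[P_\gamma]$ is the complete $r$-partite graph with classes $f_i(x^\gamma)+U_\gamma$. Translating its $i$th class by $w_i$, for each $i\in I_\gamma$, is an automorphism of this graph. Therefore, $T[P_\gamma]$ has a decomposition containing $Q_\gamma$.

Suppose that the sets $P_\gamma$ are pairwise disjoint, and let $P$ be their union. Then $T[P]$ has a decomposition containing every $Q_\gamma$. Exchanging these for the cliques $Q'_\gamma$ gives a decomposition containing $z$.

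The points of $P$ are given by the at most $q^6$ expressions
\begin{equation}\label{points}
x^\gamma+\sum_{i\in I_\gamma}(\mu_iw_i,\nu_iw_i),\qquad\gamma\in\F_q^2,\quad\mu_i,\nu_i\in\F_q.
\end{equation}
Fix one expression, and choose $i\ne j$ with $I_\gamma\subseteq\{i,j\}$. Let $y=\tau(z_iz_j)$. By~\eqref{wi}, $w_k=-f_k(x^\gamma-y)$ for each $k\in I_\gamma$, so the expression is equal to $y+B(x^\gamma-y)$, where
\[
B=\begin{pmatrix}1&0\\0&1\end{pmatrix}-\sum_{k\in I_\gamma}\begin{pmatrix}\mu_k\\\nu_k\end{pmatrix}\begin{pmatrix}1&k\end{pmatrix}.
\]
The point $x^\gamma$ is uniform on $W^2$. Thus, the expression is uniform on $W^2$ if $B$ has rank $2$, and is uniform on a fixed line through $y$ if $B$ has rank $1$. The case $B=0$ occurs only when $|I_\gamma|=2$, and then for exactly one choice of the coefficients. These expressions give precisely the points of $\tau(z)$. Let our list consist of all the other expressions.

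It remains to show that the expressions~\eqref{points} are distinct with probability at least $1/2$. If two coincide, then one of the two coordinates gives a relation $\beta u+\sum_i\alpha_iw_i=0$ with $(\beta,\alpha)\ne0$ and at most four non-zero $\alpha_i$. This relation reads
\[
\sum_i\alpha_iz_i-\Big(\sum_i\alpha_i\Big)a_1-\Big(\sum_ii\alpha_i\Big)a_2+\Big(\beta-\sum_ii^2\alpha_i\Big)u=0.
\]
If one of $a_1$, $a_2$ and $u$ has a non-zero coefficient, then this has probability $1/N$. Otherwise $\alpha\ne0$ and $\sum_i\alpha_i=0$, so it cannot hold, as $z$ is generic. There are at most $r^4q^5\le N/2$ relations to consider, which completes the proof.
\end{proof}

\subsection{An absorber with small degrees}
We first construct the graph $A$ abstractly, and embed it afterwards.

\begin{lemma}\label{absorber}
For each balanced $r$-partite graph $L$, there is an $r$-partite graph $A$, whose classes contain those of $L$, with the following properties.
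\begin{itemize}
\item[(i)] $V(L)$ is independent in $A$, and both $A$ and $A\cup L$ are decomposable.
\item[(ii)] Each $v\in V(L)$ has degree $(r-2)d_L(v)$ in $A$, and all other vertices have degree at most $4r^2$.
\item[(iii)] $e(A)$ and $|V(A)\setminus V(L)|$ are both at most $6r^4e(L)$.
\end{itemize}
\end{lemma}
\begin{proof}
Call an $r$-partite graph a \emph{lift} if each vertex has exactly one neighbour in each other class. Write $\Lambda\to J$ if $\Lambda$ is a lift and there is a class-preserving homomorphism $\phi:\Lambda\to J$ which is bijective on edges.

Suppose that $\Lambda\to J$, where $\Lambda$ and $J$ are vertex-disjoint. We build a \emph{transformer} $R$ such that $R\cup\Lambda$ and $R\cup J$ are both decomposable. For each edge $ab$ of $\Lambda$, take a clique $Z_{ab}$ of $r-2$ new vertices, one in each class not containing $a$ or $b$. Join these vertices to $a$, $b$, $\phi(a)$ and $\phi(b)$.

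Now let $a$ be a vertex of $\Lambda$ in class $i$, and identify $[r]\setminus\{i\}$ with $\Z_{r-1}$. For distinct $j,k\in\Z_{r-1}$, let $z(j,k)$ be the vertex of $Z_{ab}$ in class $k$, where $b$ is the neighbour of $a$ in class $j$. For each non-zero $t\in\Z_{r-1}$, add a clique $Y_{a,t}$ on $\{z(j,j+t):j\in\Z_{r-1}\}$. These $r-2$ cliques partition the vertices of $\bigcup_bZ_{ab}$. Each of their edges joins some $Z_{ab}$ to some $Z_{ab'}$ with $b\ne b'$, so no edge is added twice.

The graph $R\cup\Lambda$ is decomposed by the cliques $Z_{ab}+a+b$ and $Y_{a,t}+\phi(a)$. The graph $R\cup J$ is decomposed by the cliques $Z_{ab}+\phi(a)+\phi(b)$ and $Y_{a,t}+a$. Moreover, $R$ has $(r-2)e(\Lambda)$ new vertices, each with degree $3r-3$, and every edge of $R$ contains one of them. The degree in $R$ of a vertex of $\Lambda$ or $J$ is $r-2$ times its degree in that graph.

As $L$ is balanced, we can split its vertices to get a lift $\Lambda_0\to L$. Label each class of $\Lambda_0$ by the same set $[h]$. The matching between classes $i<j$ is then given by a permutation $\pi_{ij}$. Suppose we replace one $\pi_{ij}$ by $\sigma\pi_{ij}$, where $\sigma$ is an involution. The old and new lifts become the same graph when each $a$ in class $j$ is identified with $\sigma(a)$. This graph is simple, as two vertices in the same class of a lift have no common neighbour, and it has maximum degree at most $2(r-1)$.

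Every permutation is a product of two involutions, so at most $r(r-1)$ replacements make each $\pi_{ij}$ the identity. We thus have vertex-disjoint graphs
\[
L=J_0\leftarrow J_1\to J_2\leftarrow J_3\to\dots\leftarrow J_s,
\]
where $s\le2r^2$ and $J_s$ is a disjoint union of $r$-cliques. Let $R_k$ be a transformer for $J_{k-1}$ and $J_k$, with its own new vertices, and let $A=\bigcup_{k=1}^s(R_k\cup J_k)$. Then $A$ is decomposable, as is $A\cup L=J_s\cup\bigcup_{k=1}^s(J_{k-1}\cup R_k)$. This proves (i).

For $k\ge1$, each vertex of $J_k$ has degree at most $2(r-1)(2r-3)\le4r^2$ in $A$, which gives (ii). Each $R_k\cup J_k$ has at most $3r^2e(L)$ edges, and each vertex outside $V(L)$ has degree at least $2$, which gives (iii).
\end{proof}

\subsection{Proof of Lemma~\ref{partitelemma}}
\begin{proof}
Identify each class of $G$ with $W$ by an independent uniformly random bijection, and let $H=K-E(G)$. Fix a line $\ell$ and $i<j$, and consider the edges $e$ between $W_i$ and $W_j$ with $\tau(e)\in\ell$. If $\ell$ is a vertex of $W_i\cup W_j$, then at most $\theta_0N$ of them are in $H$. Otherwise, they form a uniformly random perfect matching between the two classes of $G$. With $s=\lceil6\theta_0N\rceil$, at least $s$ of them are then in $H$ with probability at most
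\[
\binom Ns(\theta_0N)^s\frac{(N-s)!}{N!}=\frac{(\theta_0N)^s}{s!}\le2^{-s}\le2^{-6\sqrt N}.
\]
By a union bound, we can choose the bijections so that $X_0=\tau(H)$ is $\Delta_0$-bounded, where $\Delta_0=3r^2\theta_0N$.

Let $L=T[X_0]-E(H)$. Then $L$ is balanced, each vertex has at most $\Delta_0$ neighbours in $L$ in each class, and $G$ is the edge-disjoint union of $L$ and $T[W^2\setminus X_0]$. Let $A$ be given by Lemma~\ref{absorber}, and call the vertices outside $V(L)$ \emph{new}. There are at most $3r^6\Delta_0N$ new vertices, and at most this many edges in $A$.

\medskip\noindent\emph{Embedding $A$.}
We extend the identity map on $V(L)$ to a class-preserving map $\phi:V(A)\to V(K)$, one new vertex $w$ at a time, using Lemma~\ref{select}. The experiment chooses $\phi(w)$ uniformly in the appropriate class. It lists the points $\tau(\phi(u)\phi(w))$, where $u$ runs over the neighbours of $w$ which are already embedded. There are at most $4r^2$ such points, and each is uniform on its anchor $\phi(u)$. Call the outcome good if
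\begin{itemize}
\item[(a)] the vertex $\phi(w)$ has been chosen at most $12r^6\Delta_0$ times before,
\item[(b)] $\phi(w)\ne\phi(u)$ for each embedded $u$ which shares a new neighbour with $w$,
\item[(c)] the vector $\phi(w)$ is not in the span of the images of any set of at most three embedded neighbours of $w$, and
\item[(d)] the listed points are distinct.
\end{itemize}
At most $N/4$ choices violate (a), and $O(r^9)$ choices violate (b) or (c). By (b) at the earlier steps, the embedded neighbours of $w$ have distinct images. Two listed points therefore have different anchors, and coincide with probability at most $1/N$. Thus, the outcome is good with probability at least $1/2$.

By (a) and Lemma~\ref{absorber}(ii), each line is the anchor of at most
\[
r^2\Delta_0+4r^2(12r^6\Delta_0+1)\le60r^8\Delta_0
\]
points. We apply Lemma~\ref{select} with $X=X_0$, $M=4r^2$ and $\Delta=60r^8\Delta_0$, which is possible as $qM^2\Delta=O(r^{15}\theta_0N)$. This gives a map $\phi$ for which the points $\tau(\phi(e))$, $e\in E(A)$, are distinct and outside $X_0$. Furthermore, $X_1=X_0\cup\tau(\phi(A))$ is $\Delta_1$-bounded for some $\Delta_1=O(r^{13}\theta_0N)$.

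In particular, $\phi$ is injective on the edges of $A\cup L$. Hence, $\phi(A)\cup L$ is decomposable, and a decomposition of $A$ maps to a decomposition $\mathcal A$ of $\phi(A)$. Each clique of $A$ has at most one vertex in $V(L)$. Any relation forbidden in the definition of a generic clique involves at least two vertices, so the last of these to be embedded would be new and would violate (c). Thus, every clique in $\mathcal A$ is generic.

\medskip\noindent\emph{Switching.}
We use Lemma~\ref{select} again, with one step for each $z\in\mathcal A$. The experiment and its good outcomes are given by Lemma~\ref{insert}. The sets $\tau(z)$, $z\in\mathcal A$, are disjoint subsets of $X_1$, so each line is an anchor in at most $\Delta_1$ steps. We may therefore take $X=X_1$, $M=q^6$ and $\Delta=q^6\Delta_1$. Here $120qM^2\Delta=O(r^{32}\theta_0N)$, which is at most $N$ as $c_0$ is small.

We obtain pairwise disjoint sets $P(z)\subseteq W^2\setminus X_0$, $z\in\mathcal A$, such that $T[P(z)]$ has a decomposition containing $z$. Using the template cliques elsewhere, we get a decomposition of $T[W^2\setminus X_0]=G-E(L)$ which contains $\mathcal A$. Replacing $\mathcal A$ by a decomposition of $\phi(A)\cup L$ gives a decomposition of $G$.
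\end{proof}

\section{Tidying up the edges between classes}\label{tidy}
We begin with the graph $\Gamma$ which tells us how to group the classes.

\begin{lemma}\label{reduced}
There is an absolute constant $C_1\ge1$ such that, for all $r\ge3$ and $m\ge1$, there is a $K_r$-decomposable graph $\Gamma$ on $[m]$ with $\delta(\Gamma)\ge m-C_1r^2m^{2/3}$.
\end{lemma}
\begin{proof}
By Ingham's theorem on gaps between primes~\cite{Ingham}, there is a constant $g$ such that $[M,M+gM^{2/3}]$ contains a prime for each $M\ge1$. Let $C_1=3(g+1)$, and use induction on $m$. If $m\le r^2$, take no edges.

Otherwise, let $M=\lceil m/r\rceil$, so that $r<M\le m/2$, and take a prime $p$ in the interval above. Split $[m]$ into $r$ classes of size $M-1$ or $M$, and identify each with a subset of $\F_p$. Take each clique $(x_1+ix_2)_{i\in[r]}$, with $x_1,x_2\in\F_p$, whose vertices are all present. These cliques are edge-disjoint. Of the $p$ potential cliques through a vertex, at most $(r-1)(p-M+1)$ are lost. Hence, each vertex has at most $(g+1)r^2m^{2/3}$ non-neighbours in other classes. Applying the induction hypothesis inside the classes leaves at most $C_1r^2(m/2)^{2/3}\le\frac23C_1r^2m^{2/3}$ further non-neighbours.
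\end{proof}

\subsection{Covering the remaining edges}
We will use two simple observations. Firstly, a multigraph on $n\ge12r$ vertices with maximum degree at most $\Delta$ is the union of at most $6r\Delta$ \emph{small} matchings, that is, matchings with at most $n/(4r)$ edges. (Colour the edges greedily with at most $2\Delta$ colours, and split each colour class into at most $3r$ parts.) Secondly, if each vertex of an $n$-vertex graph $J$ has at most $n/(2r)$ non-neighbours, then any small matching of pairs in $V(J)$ extends greedily to vertex-disjoint $r$-cliques whose other edges are in $J$.

\begin{lemma}\label{cover}
Let $r\ge3$, $3r/N\le\theta\le1/(2r)$ and $\eta=\theta/(130r^3)$. Let $\Gamma$ be a graph on $[m]$ with $\delta(\Gamma)\ge(1-\eta)m$. Let $G$ be a graph on $V_1\cup\dots\cup V_m$ in which each vertex has at most $\theta N/3$ non-neighbours in each class. Then we can remove edge-disjoint $r$-cliques from $G$ to leave a subgraph of $\Gamma(N)$ in which $d(v,V_j)\ge(1-\theta)N$ whenever $v\in V_i$ and $ij\in E(\Gamma)$.
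\end{lemma}
\begin{proof}
Let $n=mN$. Split the edges of $G$ outside $\Gamma(N)$ into at most $6r\eta n$ small matchings. We extend these in turn to vertex-disjoint cliques, using edges of $G\cap\Gamma(N)$. Each vertex will be in at most $\Delta=6r^2\eta n$ used edges.

Say $(u,j)$ is \emph{full} if at least $\theta N/3$ used edges join $u$ to $V_j$. Say an edge $uv$ of $G\cap\Gamma(N)$, with $u\in V_i$ and $v\in V_j$, is \emph{available} if it is unused and neither $(u,j)$ nor $(v,i)$ is full. For fixed $u\in V_i$, the classes $V_j$ with $(u,j)$ full contain at most $3\Delta/\theta$ vertices. At most $N\Delta$ used edges meet $V_i$, so at most $3\Delta/\theta$ vertices $v$ have $(v,i)$ full. In the graph of available edges, $u$ therefore has at most
\[
\eta n+\frac{\theta n}3+\Delta+\frac{6\Delta}\theta\le\frac{\theta n}3+\frac{43r^2\eta n}\theta\le\frac n{2r}
\]
non-neighbours. Thus, each matching can be extended using edges which are available at the start of its turn. In total, at most $\theta N/3+r\le2\theta N/3$ edges are used from any vertex to any class, as required.
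\end{proof}

\subsection{Balancing the degrees}
For a weighting $z$ of some $r$-cliques of $\Gamma$, let $\partial z(e)$ be the total weight of the cliques containing $e$. We identify cliques with their vertex sets. The following lemma is proved from Theorem~\ref{frac} in Section~\ref{calc}.

\begin{lemma}\label{weights}
Let $r\ge3$, and let $\Gamma$ be a graph on $[m]$ with edge set $E$ and $\delta(\Gamma)\ge(1-1/(200r))m$. Then there are a set $\SS$ of $r$-cliques of $\Gamma$, numbers $\psi(S)\ge1/(20r^5m^2)$ for $S\in\SS$, and a linear map $\Psi:\R^E\to\R^\SS$, with the following properties.
\begin{itemize}
\item[(i)] $\partial\Psi(X)=X$ for each $X\in\R^E$.
\item[(ii)] If $X\in[1-1/(20r^2),1]^E$, then $1.6\,\psi\le\Psi(X)\le2.4\,\psi$ on $\SS$.
\item[(iii)] Let $z\in\R^\SS$. Suppose that either $E'=E$ and $\partial z$ is a divisible integer weighting, or $E'$ is the set of edges at one vertex and the values of $\partial z$ on $E'$ are integers with sum divisible by $r-1$. Then there is some $z'\in\Z^\SS$ with $\partial z'=\partial z$ on $E'$ and $\|z'-z\|_\infty\le2r^7m^2$.
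\end{itemize}
\end{lemma}

\begin{lemma}\label{balance}
Let $r\ge3$, and let $\Gamma$ be a divisible graph on $[m]$ with $\delta(\Gamma)\ge(1-1/(200r))m$. Let $G\subseteq\Gamma(N)$ be divisible, with $d(v,V_j)\ge(1-\theta)N$ whenever $v\in V_i$ and $ij\in E(\Gamma)$. Let $D$ be an integer with
\[
\max\{20r^2\theta N,\,140r^{12}m^4\}\le D\le N/(12r).
\]
Then we can remove edge-disjoint $r$-cliques from $G$ so that all these degrees become exactly $N-D$.
\end{lemma}
\begin{proof}
Take $\SS$, $\psi$ and $\Psi$ from Lemma~\ref{weights}. For $v\in V_i$ and $ij\in E(\Gamma)$, let $p(v,j)=d(v,V_j)-(N-D)$ be the number of edges to be removed from $v$ to $V_j$. Then $p(v,j)/D\in[1-1/(20r^2),1]$. Let
\[
X(ij)=\sum_{v\in V_i}p(v,j)=e_G(V_i,V_j)-N(N-D).
\]
As $G$ and $\Gamma$ are divisible, $X$ is divisible, and $r-1$ divides $\sum_jp(v,j)$ for each $v$. Let $Y\in\Z^\SS$ be obtained from $\Psi(X)$ by Lemma~\ref{weights}(iii), with $E'=E$. We will remove $Y(S)$ cliques lying above each $S\in\SS$.

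We first decide how often each vertex is used. Fix $i$, and write $V_i=\{v_1,\dots,v_N\}$. For $v\in V_i$, let $X_v(ij)=p(v,j)$ on the edges at $i$, and let $X_v=X/N$ on all other edges. Then $\sum_{v\in V_i}X_v=X$. Let $z_k=\Psi(X_{v_1}+\dots+X_{v_k})$. For $0<k<N$, round $z_k$ to $z'_k$ by Lemma~\ref{weights}(iii), with $E'$ the set of edges at $i$. Let $z'_0=0$ and $z'_N=Y$.

For each $S\in\SS$ containing $i$, set $y(v_k,S)=z'_k(S)-z'_{k-1}(S)$. For each $v\in V_i$ and $ij\in E(\Gamma)$, we then have
\begin{equation}\label{ysums}
\sum_{S\supseteq\{i,j\}}y(v,S)=p(v,j),\qquad\text{while}\qquad\sum_{v\in V_i}y(v,S)=Y(S).
\end{equation}
Moreover, $y(v,S)$ is within $4r^7m^2\le0.6D\psi(S)$ of $\Psi(X_v)(S)$. By Lemma~\ref{weights}(ii), $D\psi(S)\le y(v,S)\le3D\psi(S)$. Hence,
\begin{equation}\label{yspread}
0<y(v,S)\le3Y(S)/N.
\end{equation}

Having done this for every $i$, we can choose, for each $S\in\SS$, a list of $Y(S)$ cliques of $\Gamma(N)$ with one vertex in each $V_i$, $i\in S$, in which each $v$ appears $y(v,S)$ times. Let $R(e)$ be the number of listed cliques containing $e$, over all $S$. Choose the lists to minimise
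\begin{equation}\label{defect}
\sum_e\max\{0,\,R(e)-\mathbf 1_{e\in E(G)}\}.
\end{equation}
By~\eqref{ysums}, it suffices to show that this sum is $0$.

Suppose not. Then some clique $Q$, in the list for $S$ say, has an edge contributing to~\eqref{defect}. Let $v\in V_i$ be an end of this edge. Call an edge \emph{free} if it is in $G$ and in no listed clique. By~\eqref{ysums}, each vertex is in at most $\theta N+D\le2D$ edges of $\Gamma(N)$ to each class which are not free.

We seek a clique $Q'$ in the list for $S$, with vertex $v'\in V_i$, such that all edges from $v'$ to $Q-v$ and from $v$ to $Q'-v'$ are free. This requires $Q'$ to avoid a set of at most $4(r-1)D$ vertices. By~\eqref{yspread}, at most $12(r-1)DY(S)/N<Y(S)$ cliques are ruled out, so $Q'$ exists. Necessarily $v'\ne v$. Swapping $v$ and $v'$ between $Q$ and $Q'$ then decreases~\eqref{defect}, a contradiction.
\end{proof}

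\section{Proof of Theorem~\ref{main}}\label{finish}
We use the Hajnal--Szemer\'edi theorem~\cite{HS}: if $k\mid h$, then every $h$-vertex graph with minimum degree at least $(1-1/k)h$ can be partitioned into vertex-disjoint copies of $K_k$.

\begin{proof}[Proof of Theorem~\ref{main}]
Let $q\in[r,2r]$ be prime. With $\theta_0$ and $C_1$ from Lemmas~\ref{partitelemma} and~\ref{reduced}, set
\[
\theta=\frac{\theta_0}{21r^2},\qquad\beta=\frac\theta{40},\qquad\eta=\frac\theta{130r^3},\qquad m_0=\big\lceil(C_1r^2/\eta)^3\big\rceil.
\]
Let $G$ be divisible, with $n_0\ge(2rm_0)^6$ vertices and $\delta(G)\ge(1-\beta/2)n_0$. We have $(2rm_0)^6=O(r^{708})$ and $1/\beta=O(r^{34})$. As $r\ge3$, both conditions follow from $\delta(G)\ge(1-r^{-C})|G|$ when $C$ is a large absolute constant.

Let $N$ be the largest power of $q$ with $N\le n_0/m_0$. Let $m=\lfloor n_0/N\rfloor$ and $n=mN$. Then $m_0\le m\le2rm_0$ and $N\ge m^5$.

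We first remove $n_0-n<n_0/m_0$ vertices, one at a time. To remove $w$, we partition its current neighbourhood into copies of $K_{r-1}$, delete the $r$-cliques these form with $w$, and delete $w$. This preserves divisibility. Each such step creates fewer than $r$ non-neighbours for any other vertex, so each vertex always has at most $\beta n_0/2+rn_0/m_0\le\beta n_0$ non-neighbours. The neighbourhood of $w$ therefore has size $h\ge n_0/2$, with $(r-1)\mid h$, and induces a graph with minimum degree at least $(1-2\beta)h$. Thus, the partition exists by the Hajnal--Szemer\'edi theorem.

In the remaining graph, each vertex has at most $2\beta n$ non-neighbours. Partition its vertices uniformly at random into classes $V_1,\dots,V_m$ of size $N$, and let $t=\lceil\theta N/3\rceil$. A given vertex has at least $t$ non-neighbours in a given class with probability at most
\[
\binom Nt(2\beta)^t\le(2e\beta N/t)^t\le2^{-t}\le2^{-\sqrt N/3}.
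\]
As $nm\le N^2$, we can choose a partition in which this never happens.

By Lemma~\ref{reduced}, there is a decomposable graph $\Gamma$ on $[m]$ with $\delta(\Gamma)\ge(1-\eta)m$. Apply Lemma~\ref{cover}, and then Lemma~\ref{balance} with $D=\lceil20r^2\theta N\rceil\le\theta_0N$. Here $D\ge140r^{12}m^4$, as $N\ge m^5$ and $m\ge m_0$. We are left with a subgraph of $\Gamma(N)$ which is $(N-D)$-regular between $V_i$ and $V_j$ for each $ij\in E(\Gamma)$.

The decomposition of $\Gamma$ splits this subgraph into edge-disjoint balanced $r$-partite graphs. Each is decomposable by Lemma~\ref{partitelemma}. Together with the cliques already removed, this gives a decomposition of $G$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{designs}]
For (i), the uncovered edges form a divisible graph in which each vertex has at most $1+(r-1)n/r^{C+1}\le n/r^C$ non-neighbours. Theorem~\ref{main} applies to this graph.

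For (ii), the conditions still hold if $\lambda$ is replaced by $\gcd(\lambda,r(r-1))$. By repeating cliques, we may therefore assume that $\lambda<r^2$. Let $0\le d<r(r-1)$ satisfy $d\equiv n-1\pmod{r(r-1)}$. Then $nd$ is even, so there is a $d$-regular graph $H$ on $[n]$. The graph $G=K_n-E(H)$ is divisible, and hence so is $\lambda H=\lambda K_n-\lambda G$.

Split $\lambda H$ into at most $6r^5$ small matchings. Extend each in turn to vertex-disjoint $r$-cliques, using unused edges of one copy of $G$. This is possible, as each vertex always has at most $7r^6\le n/r^C$ non-neighbours in this copy (and we may assume that $C\ge2$). What remains of the copy is divisible. Theorem~\ref{main} decomposes it, as well as the other $\lambda-1$ copies of $G$.
\end{proof}

\section{Dense graphs with no decomposition}\label{none}
We prove Theorem~\ref{lower} by counting. Once a positive fraction of the cliques in a decomposition is known, a typical further clique is determined by $O(\log n)$ of its vertices. Decomposable graphs therefore have short descriptions.

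\begin{proof}[Proof of Theorem~\ref{lower}]
Let $C'$ be large, and let $\sigma$ be a multiple of $r(r-1)$ with $\e n/2\le\sigma\le\e n-1$. Take $\lfloor n/(4\sigma)\rfloor\ge n/(8\sigma)$ disjoint subsets of $[n]$ with size $4\sigma$. Call these sets, and the remaining single vertices, \emph{groups}.

Split each group of size $4\sigma$ into $\sigma$ left pairs and $\sigma$ right pairs. Between each left pair and each right pair in the same group, delete from $K_n$ one of the two perfect matchings. This gives a family of at least $2^{\sigma n/8}$ graphs. Each vertex loses $0$ or $\sigma$ edges, and each of these groups loses $2\sigma^2$ edges. Thus, every graph in the family is divisible and has minimum degree at least $(1-\e)n$. Vertices in different groups are always adjacent.

Suppose that $G$ is in this family and has a decomposition $\mathcal Q$. Note that $|\mathcal Q|\le2n^2/r^2$. Call $Q\in\mathcal Q$ \emph{concentrated} if more than half of its vertices lie in one group. Such a clique has at least $r^2/9$ edges inside a group. There are at most $2\sigma n$ pairs inside groups, so at most $18\sigma n/r^2$ cliques are concentrated. For any other $Q\in\mathcal Q$, the edges of $Q$ between different groups form a graph with minimum degree at least $r/2$. By Dirac's theorem, they contain a matching with $\lfloor r/2\rfloor$ edges. Fix one such matching for each of these cliques.

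Give each $Q\in\mathcal Q$ an independent uniformly random time $t_Q\in(0,1]$, and let $j_Q=\lceil4\log n/t_Q\rceil$. If $Q$ is concentrated or $2j_Q\ge r$, let $J_Q=V(Q)$. Otherwise, let $J_Q$ be the vertex set of the first $j_Q$ edges of its matching.

In the latter case, each $w\notin V(Q)$ has at least $j_Q$ neighbours in $J_Q$. The corresponding edges lie in distinct cliques of $\mathcal Q\setminus\{Q\}$, since two cliques of $\mathcal Q$ share at most one vertex. Given $t_Q$, the probability that none of these cliques is earlier than $Q$ is at most $(1-t_Q)^{j_Q}\le n^{-4}$. Hence, with probability at least $1-1/n$, the following holds whenever $|J_Q|<r$: the vertices of $Q$ are exactly those which are not joined to $J_Q$ by an edge of an earlier clique. In this event, the sets $J_Q$, listed in order of time, determine $\mathcal Q$, and hence $G$.

If $Q$ is not concentrated, then
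\[
\mathbb E|J_Q|\le\int_0^1\min\{r,10\log n/t\}\,dt\le11\log n\log r.
\]
By Markov's inequality, there is therefore a list which determines $G$ and has total length at most
\[
L=\frac{44n^2\log n\log r}{r^2}+\frac{18\sigma n}r.
\]
Marking the first vertex of each set turns this list into a word over $2n$ letters. The number of decomposable graphs in our family is thus at most $(2n)^{L+1}\le2^{3L\log n}$. Finally, as $\e n\le2\sigma$ and $\log n\le r/\sqrt{8C'}$, we have
\[
3L\log n\le\Big(\frac{264}{C'}+\frac{54}{\sqrt{8C'}}\Big)\sigma n<\frac{\sigma n}8.
\]
Some graph in the family therefore has no decomposition.
\end{proof}

\section{Proof of Lemma~\ref{weights}}\label{calc}
\begin{proof}
Let $\kappa=r(r-1)$. By the degree condition, any set of at most $2r$ vertices of $\Gamma$ has a common neighbour.

\medskip\noindent\emph{Isolating an edge.}
Let $T$ be an $(r+2)$-clique of $\Gamma$, and let $e$ be an edge of $T$. For each $r$-set $S\subseteq T$, let
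\[
d_{T,e}(S)=\begin{cases}2&\text{if }|S\cap e|=2,\\-(r-2)&\text{if }|S\cap e|=1,\\(r-1)(r-2)&\text{if }|S\cap e|=0,\end{cases}
\]
and let $d_{T,e}$ be $0$ on all other cliques. For an edge $e'$ of $T$ sharing $2$, $1$ or $0$ vertices with $e$, the value of $\partial d_{T,e}(e')$ is, respectively,
\begin{gather*}
2\tbinom r2=\kappa,\qquad2\tbinom{r-1}2-(r-1)(r-2)=0,\\
\text{or}\qquad2\tbinom{r-2}2-2(r-2)^2+(r-1)(r-2)=0.
\end{gather*}
Hence, $\partial d_{T,e}=\kappa\mathbf 1_e$. For a fixed $r$-set $S\subseteq T$, the three cases in the definition occur for $\binom r2$, $2r$ and $1$ edges $e$ respectively. Therefore,
\begin{equation}\label{dsums}
\sum_{e\in E(T)}d_{T,e}(S)=2\qquad\text{and}\qquad\sum_{e\in E(T)}|d_{T,e}(S)|\le4r^2.
\end{equation}

\medskip\noindent\emph{The lattice of cliques.}
Let $\mathcal L\subseteq\Z^E$ be generated by the edge sets of the $r$-cliques of $\Gamma$. We claim that $\mathcal L$ contains every divisible $X\in\Z^E$.

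Any two vertices have an $(r-1)$-clique in their common neighbourhood. The vertex sets of the $r$-cliques therefore generate all vectors in $\Z^m$ with sum divisible by $r$. The degree vector of $X$ is $r-1$ times such a vector. After subtracting an element of $\mathcal L$, we may thus assume that all degrees of $X$ are $0$. Then $X$ is a sum of closed walks whose edges have alternating signs.

For vertices $a$ and $a'$ with a common neighbour $b$, let $[a,a']$ be the class of $ab-ba'$ modulo $\mathcal L$. This does not depend on $b$. Indeed, if $b'$ is another choice and $Z$ is an $(r-2)$-clique in the common neighbourhood of $a,a',b,b'$, then the signed sum of cliques
\[
(Z+a+b)-(Z+a'+b)-(Z+a+b')+(Z+a'+b')
\]
is equal to $(ab-ba')-(ab'-b'a')$. Using a common neighbour of three vertices gives $[a,a']+[a',a'']=[a,a'']$. Each alternating closed walk is thus in $\mathcal L$, proving the claim.

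Now restrict $\mathcal L$ to the edges at a vertex $i$. The restriction contains a vector with sum $r-1$. It also contains $ij-ij'$ for any neighbours $j$ and $j'$ of $i$, by taking two cliques which differ only in $j$ and $j'$. Hence, it contains every integer vector with sum divisible by $r-1$.

\medskip\noindent\emph{Constructing $\Psi$.}
As $100(r+2)\le200r$, Theorem~\ref{frac} gives a fractional $K_{r+2}$-decomposition $\omega_0$ of $\Gamma$. By Carath\'eodory's theorem, we may assume that its support $\TT$ has size at most $|E|$.

The lattice generated by the $r$-cliques inside members of $\TT$ contains $\kappa\Z^E$. If it is not $\mathcal L$, take an $r$-clique outside it, extend this to an $(r+2)$-clique, and add that to $\TT$. Each addition at least halves the index of the lattice in $\Z^E$, so there are at most $|E|\log_2\kappa\le r|E|$ additions. At the end, $|\TT|\le rm^2$. Let $\SS$ be the set of $r$-cliques inside members of $\TT$. Then $\SS$ generates $\mathcal L$, and $|\SS|\le2r^3m^2$.

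For each $T\in\TT$, let $\omega(T)=\omega_0(T)+1/(20r^3m^2)$. For each $e\in E$, let $c(e)=\sum_{T\ni e}\omega(T)$, so that $1\le c(e)\le1+1/(20r^2)$. Define
\[
\Psi(X)=\frac1\kappa\sum_{T\in\TT}\omega(T)\sum_{e\in E(T)}\frac{X(e)}{c(e)}\,d_{T,e}
\qquad\text{and}\qquad
\psi(S)=\frac1\kappa\sum_{T\in\TT:S\subseteq T}\omega(T).
\]
Then $\psi(S)\ge1/(20r^5m^2)$, and (i) holds as $\partial d_{T,e}=\kappa\mathbf 1_e$. For $X$ as in (ii), each ratio $X(e)/c(e)$ is in $[1-1/(10r^2),1]$. By~\eqref{dsums}, the inner sum at any $S\subseteq T$ is then within $0.4$ of $2$. This gives (ii).

\medskip\noindent\emph{Rounding.}
Let $z$ and $E'$ be as in (iii). In both cases, our description of $\mathcal L$ gives some $z_0\in\Z^\SS$ with $\partial z_0=\partial z$ on $E'$. Choose $z_1\in\Z^\SS$ with $z_1\equiv z_0\pmod\kappa$ and $\|z_1-z\|_\infty<\kappa$. On $E'$, we have $\partial(z-z_1)=\partial(z_0-z_1)=\kappa w$ for an integer vector $w$, and
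\[
\sum_{e\in E'}|w(e)|\le\tbinom r2|\SS|\le r^5m^2.
\]
For each $e\in E'$, choose $T_e\in\TT$ containing $e$. Let $z'=z_1+\sum_{e\in E'}w(e)\,d_{T_e,e}$. Then $\partial z'=\partial z$ on $E'$, and $\|z'-z\|_\infty\le\kappa+r^7m^2\le2r^7m^2$, as required.
\end{proof}

\end{document}
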